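\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setup}[thm]{Setup}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\bM}{\mathbf M}
\newcommand{\mc}{\mathcal}
\newcommand{\ve}{\varepsilon}
\newcommand{\step}[1]{\medskip\emph{Step #1.}}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PsAut}{PsAut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Sym}{Sym}
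\DeclareMathOperator{\ord}{ord}
\newcommand{\sAut}{\Aut^{\mathrm{sl}}}
\newcommand{\sPs}{\PsAut^{\mathrm{sl}}}

\begin{document}

\title[Generalised Cone Conjecture in higher dimensions]{The Generalised Cone Conjecture\\ for rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Generalised Cone Conjecture of Lazi\'c, Stenger and Xie for rationally connected varieties of dimension $n$, assuming the existence of minimal models in dimension $n-1$. This assumption is a theorem for $n\leq5$, and a proof for all $n$ has been announced. For arbitrary varieties, we reduce the conjecture to the effective form of the classical Cone Conjecture on the base of the maximal rationally connected fibration.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Our main result is the rationally connected case of the Generalised Cone Conjecture from \cite{LSX1}.

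\begin{thmA}\label{thm:A}
Assume the existence of minimal models for smooth varieties of dimension at most $n-1$. Let $(X,B+M)$ be a very general klt Calabi--Yau generalised pair of dimension $n$ such that $X$ is rationally connected. Then:
\begin{enumerate}[\normalfont (a)]
\item $\sAut(X,B)$ acts on $\Nef^e(X)$ with a rational polyhedral fundamental domain,
\item $\sPs(X,B)$ acts on $\Mov^e(X)$ and on $\Eff(X)$ with rational polyhedral fundamental domains,
\item the small $\Q$-factorial modifications of $X$ form finitely many orbits under $\sPs(X,B)$.
\end{enumerate}
\end{thmA}

The theorem is unconditional for $n\leq5$. The existence of minimal models in all dimensions is announced in the preprints \cite{Ope26a,Ope26b}. Granting it, Theorem \ref{thm:A} holds for every $n$.

As in \cite{LSX1}, a \emph{klt Calabi--Yau generalised pair} consists of a $\Q$-factorial projective klt pair $(X,B)$ and a nef $\R$-divisor $M$ with $K_X+B+M\equiv0$. The main examples are manifolds with nef anticanonical class. The conjecture predicts that, for a very general such pair, some groups of geometric origin act on $\Nef^e(X)$ and $\Mov^e(X)$ with rational polyhedral fundamental domains. Beyond surfaces it specifies neither the groups nor the meaning of ``very general'', so we have to supply both.

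Our groups consist of \emph{semilinear} automorphisms and pseudo-automorphisms. These are isomorphisms, respectively isomorphisms in codimension one, between $(X,B)$ and its conjugates under $\Aut(\C)$. Semilinear automorphisms preserve the N\'eron--Severi lattice, the intersection form, the canonical class and the nef and effective cones. On a surface they are therefore Cremona isometries. Semilinear pseudo-automorphisms, like ordinary ones, preserve the volume function in place of the top intersection form. We call a pair \emph{very general} if it is conjugate to the very general fibre of each of its deformations, see Definition \ref{dfn:vg}. Every pair is a specialisation of a very general one. Some genericity assumption is unavoidable by \cite{LSX2,LSX3}.

In general, the base of the maximal rationally connected (MRC) fibration of $X$ is birational to a $\Q$-factorial terminal variety $Z_0$ with $K_{Z_0}\equiv0$. We say that $Z_0$ satisfies the \emph{effective Cone Conjecture} if $\Eff(Z_0)=\Bir(Z_0)\cdot\Pi$ for some rational polyhedral cone $\Pi$. Our second result shows that this is all that remains to be proved.

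\begin{thmA}\label{thm:B}
Assume the existence of minimal models for smooth varieties of dimension at most $n-1$. Let $(X,B+M)$ be a very general klt Calabi--Yau generalised pair of dimension $n$. If $Z_0$ satisfies the effective Cone Conjecture, then all the conclusions of Theorem \ref{thm:A} hold.
\end{thmA}

When good minimal models exist, the effective Cone Conjecture is equivalent to the classical movable Cone Conjecture \cite{GLSW}. In that case the whole Generalised Cone Conjecture follows from the Morrison--Kawamata conjecture. The hypothesis on $Z_0$ is known if $\dim Z_0\leq2$ or if $Z_0$ is an abelian variety \cite{Tot10,PS12,GLSW}. We prove nothing new about $Z_0$ itself.

The Generalised Cone Conjecture for surfaces was established in \cite{LSX1,LSX2} by means of Sakai's classification and root systems; the explicit genericity condition used there covers more surfaces than ours. The blowup of $\mathbb P^3$ at eight very general points was treated in \cite{SX23}. The closest result to ours is that of F.~Xu \cite{Xu26}, who proves the classical Cone Conjecture for rationally connected klt Calabi--Yau pairs, that is for $M=0$, assuming the existence of good minimal models in dimension $n$. That paper also rests on the boundedness of Mori fibre spaces. When $M\neq0$ there are two further difficulties: a nef divisor need not be semiample, and $\PsAut(X)$ can be trivial although the cones are not polyhedral.

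The proof has three parts. In Section \ref{sec:bounded} we use Birkar's theorems on Fano fibrations \cite{Bir23,Bir24} to write every rational pseudoeffective class as a positive combination of classes of bounded degree on a bounded modification of $X$. In Section \ref{sec:nonvan} we show that these classes are effective. This cannot be avoided, since the conjecture implies that $M$ is numerically effective; for earlier work on that question see \cite{LMPTX23,Ope26c}. The key device in this part, a Frobenius determinant on a $\mathbb P^1$-bundle over $X\times X$, is taken from the proof of canonical nonvanishing in \cite{Ope26a}, see also \cite{Jet26}. We prove in full the version that we need. In Section \ref{sec:orbits} we show that the bounded modifications of a very general pair form finitely many orbits, by comparing transcendence degrees of fields of definition. The theorems then follow from Looijenga's results \cite{Loo14}, along the lines of \cite{GLSW}.

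\section{Preliminaries}\label{sec:prelim}

Varieties are normal, projective and complex, except for families and their bases. We write $D\preceq D'$ if $D'-D$ is pseudoeffective. A class is \emph{effective} if it lies in $\Eff(X)$, and $\Nef^e(X)=\Nef(X)\cap\Eff(X)$, $\Mov^e(X)=\overline{\Mov}(X)\cap\Eff(X)$. We abbreviate ``small $\Q$-factorial modification'' to \emph{SQM}, and we identify divisors on $X$ with their transforms on an SQM.

We denote by $(\mathrm M_n)$ the existence of minimal models for smooth varieties of dimension at most $n-1$, in the sense of \cite{LT22}. By \cite[Section 1]{LT22} and \cite{TX23}, it implies that a $\Q$-factorial NQC klt generalised pair of dimension at most $n$ has a terminating MMP in each of the following cases: its dimension is smaller than $n$, it is uniruled, or its adjoint divisor is effective.

\subsection{Calabi--Yau structures}

For induction we need nef parts which live on higher models. A \emph{Calabi--Yau structure} on a $\Q$-factorial variety $X$ is a klt generalised pair $(X,B,\bM)$ in the sense of \cite{BZ16}, with rational coefficients, such that $K_X+B+\bM_X\sim_\Q0$. We write $a(E)$ for its log discrepancies, and we say that $X$ is \emph{of Calabi--Yau type}. The structure passes, with the same log discrepancies, to every $\Q$-factorial birational contraction of $X$. Only finitely many exceptional divisors $E$ satisfy $a(E)\leq1$. Any set of them can be extracted on a $\Q$-factorial model, which again inherits the structure \cite[Section 4]{BZ16}.

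\begin{lem}\label{lem:perturb}
Let $X$ have a Calabi--Yau structure, let $G$ be a big $\Q$-divisor and let $0<\eta<1$. For every small rational $\lambda>0$ there is a big $\Q$-divisor $\Delta\geq0$ such that $K_X+\Delta\sim_\Q\lambda G$ and
$$(1-\eta)\,a(E)\leq a(E,X,\Delta)\leq a(E)\quad\text{for all divisors $E$ over $X$}.$$
\end{lem}

\begin{proof}
Take a log resolution $W$ to which $\bM$ descends, with crepant boundary $B_W$, on which $G\sim_\Q A+\Gamma$ with $A$ ample and $\Gamma\geq0$. Let $\Theta\sim_\Q\bM_W+\lambda A$ be general with small coefficients, and push forward $B_W+\lambda\Gamma+\Theta$.
\end{proof}

In particular, a nef and big Cartier divisor on $X$ is semiample and has no higher cohomology, and every big $\Q$-divisor has a terminating MMP \cite{BCHM10}. The next lemma brings the pairs from the introduction into this setting.

\begin{lem}\label{lem:rational}
Let $(X,B+M)$ be a klt Calabi--Yau generalised pair. Then there is a $\Q$-divisor $B'$ with the same support as $B$ such that $(X,B')$ is klt and $-(K_X+B')$ is nef.
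\end{lem}

\begin{proof}
Let $B_i$ be the components of $B$, and fix $\lambda>0$ such that all $(X,B\pm\lambda B_i)$ are klt pairs. An extremal ray of $\overline{NE}(X)$ on which some $B_i$ is nonzero is negative for one of these pairs. It is therefore spanned by a curve, and a curve $C$ of minimal degree in it satisfies $(-M\pm\lambda B_i)\cdot C\geq-2\dim X$ for all $i$. Hence only finitely many vectors $(K_X\cdot C,(B_i\cdot C)_i)$ occur. On all other extremal rays, $-(K_X+B')$ agrees with $M$ for every $B'\in\sum\R B_i$. Thus the divisors $B'$ with $-(K_X+B')$ nef form a rational polyhedron containing $B$.
\end{proof}

\begin{lem}\label{lem:geography}
Assume $(\mathrm M_n)$. Let $X$ be of Calabi--Yau type of dimension $n$, and let $\Pi\subseteq\Eff(X)$ be a rational polyhedral cone. Then $\Pi\cap\Nef(Y)$ is rational polyhedral for every SQM $Y$ of $X$, and finitely many of these cones cover $\Pi\cap\overline{\Mov}(X)$.
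\end{lem}

\begin{proof}
We follow Shokurov's argument. Let $\Pi$ be spanned by a rational polytope $P$ of effective divisors such that $(X,B+D,\bM)$ is klt for all $D\in P$. The first claim is the rationality of Shokurov's polytope \cite[Section 3]{HL22}. The MMP of a movable class contracts no divisor. So it suffices to find finitely many birational contractions such that each $D\in P$ has a terminating MMP given by one of them.

We use induction on $\dim P$. By compactness we may work near one point $D_0\in P$. A terminating $D_0$-MMP is a partial $D$-MMP for all nearby $D$, so we may assume that $D_0$ is nef. By the first claim, $D_0$ is a positive combination of nef Cartier divisors. By the bound on lengths of extremal rays, after shrinking $P$ every $D$-MMP with $D\in P$ is $D_0$-trivial \cite[Section 3]{HL22}. Each $D\neq D_0$ lies on a segment from $D_0$ to a point $D_1$ of a proper face of $P$, and a terminating $D_1$-MMP is then a terminating $D$-MMP. We conclude by induction.
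\end{proof}

\subsection{Very general pairs and semilinear automorphisms}

For $\sigma\in\Aut(\C)$, the base change $(X^\sigma,B^\sigma)$ is called a \emph{conjugate} of $(X,B)$. We always keep the components of $B$ labelled.

\begin{dfn}
The group $\sPs(X,B)$ consists of all automorphisms of the field $\C(X)$ which map $\C$ onto itself, permute the valuations of the prime divisors of $X$, and fix those of the components of $B$. The subgroup $\sAut(X,B)$ consists of those induced by automorphisms of the scheme $X$.
\end{dfn}

The group $\sPs(X,B)$ acts on $N^1(X)_\R$. It preserves the lattice of classes of Weil divisors and the cones $\Eff(X)$ and $\overline{\Mov}(X)$. It permutes the ample cones of the SQMs of $X$, and $\sAut(X,B)$ is the stabiliser of $\Amp(X)$. Fundamental domains always refer to the images of these groups in $\mathrm{GL}(N^1(X)_\R)$.

\begin{dfn}\label{dfn:vg}
Let $(X,B+M)$ be a klt Calabi--Yau generalised pair, and let $B_i$ be the components of $B$. A \emph{deformation} consists of a flat projective morphism $\mc X\to T$ to a smooth pointed curve with central fibre $X$, and of prime divisors $\mc B_i$ restricting to $B_i$, such that:
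\begin{enumerate}[\normalfont (i)]
\item $K_{\mc X}$ and all $\mc B_i$ are $\Q$-Cartier,
\item $N^1(\mc X/T)_\R\to N^1(X)_\R$ is surjective,
\item very general fibres are $\Q$-factorial.
\end{enumerate}
The pair is \emph{very general} if the very general fibres of each of its deformations are isomorphic to conjugates of $(X,B)$.
\end{dfn}

\begin{rem}
This is the usual notion from moduli theory. Embed $X$ by a very ample line bundle without higher cohomology. The embedded variety and its labelled divisors give a point of a parameter scheme of finite type over $\Q$. Among the generisations of this point whose geometric fibres are klt Calabi--Yau generalised pairs, choose a maximal one, $\xi$. Then every complex fibre over $\xi$ is very general. Indeed, in any deformation the embedding extends after a base change by (ii). Hence a very general fibre lies over a generisation of $\xi$, and so over $\xi$ itself.
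\end{rem}

\subsection{Boundedness}

In the next statement, ``bounded'' means bounded in terms of the numbers $n,r,p,\epsilon$ which occur in it. A structure is \emph{$\epsilon$-lc} if $a(E)\geq\epsilon$ for all $E$, where $0<\epsilon\leq1$ is rational.

\begin{thm}\label{thm:birkar}
Let $X$ have dimension $n$ and an $\epsilon$-lc Calabi--Yau structure $(X,B,\bM)$. In {\normalfont(a)} and {\normalfont(b)}, let $f\colon X\to Z$ be a contraction such that $-K_X$ is big over $Z$, for instance a birational morphism.
\begin{enumerate}[\normalfont (a)]
\item If $Z$ is $\Q$-factorial, then it has a $\delta$-lc Calabi--Yau structure with $\delta=\delta(n,\epsilon)$. It satisfies $a(V)\leq a(P)/m$ whenever $P$ and $V$ are divisors over $X$ and $Z$ with $\ord_P|_{\C(Z)}=m\ord_V$.
\item If $A$ is very ample on $Z$ and $A^{\dim Z}\leq r$, then $X$ carries a very ample divisor $H\succeq f^*A$ with $H^n$ bounded.
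\item If $X$ carries a very ample divisor $H$ with $H^n\leq r$, then a bounded multiple of every Weil divisor on $X$ is Cartier.
\item If moreover $pB$ is integral and $p\bM$ is b-Cartier, then $\bM$ descends to a log resolution $W\to X$ belonging to a bounded family of morphisms.
\item If $F$ is a rationally connected $\epsilon$-lc variety of dimension at most $n$ with $K_F\sim_\Q0$, then its discrepancies lie in $\frac1I\Z$ with $I$ bounded.
\end{enumerate}
\end{thm}

\begin{proof}
For $A$ ample on $Z$, apply Lemma \ref{lem:perturb} to $-K_X+f^*A$ and divide $\Delta$ by $1+\lambda$. We obtain an ordinary pair with $K_X+\Delta\sim_\Q\frac\lambda{1+\lambda}f^*A$, whose log discrepancies agree with the $a(E)$ up to a factor of $2$. Now (a) follows from the canonical bundle formula \cite{Fil20} and \cite[Theorem 1.1]{Bir23}, and (b) is the boundedness of Fano type fibrations \cite{Bir21a,Bir24}. Part (c) is \cite[Theorem 1.2]{HJ25}, which holds for $\Q$-Cartier Weil divisors in any bounded family of klt varieties. Part (d) is the descent of nef divisors to bounded models \cite[Theorem 1.5 and Proposition 3.12]{Bir21b}. The varieties in (e) are bounded up to isomorphism in codimension one by \cite[Theorem 1.6]{Bir23}, so \cite{HJ25} applies again.
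\end{proof}

Let $H$ be very ample on a $\Q$-factorial variety $X$ of dimension $n$, and let $E$ be an exceptional prime divisor of a birational morphism $g\colon Y\to X$ with $Y$ $\Q$-factorial. General projections of $X$ onto $\mathbb P^n$ and onto a hypersurface give
\begin{equation}\label{eq:degrees}
-K_X\preceq(n+1)H,\qquad K_X\preceq(H^n)H,\qquad E\preceq K_Y+(n+1)g^*H.
\end{equation}

\subsection{Group actions}

For an open strictly convex cone $\mc C$, let $\mc C^+$ be the convex hull of the rational points of its closure.

\begin{lem}\label{lem:looijenga}
Let a linear group $\Gamma$ preserve $\mc C$ and a lattice. Let $\Pi\subseteq\mc C^+$ be a rational polyhedral cone such that $\Gamma\cdot\Pi$ contains all rational points of $\mc C$. Then $\Gamma\cdot\Pi=\mc C^+$, and $\Gamma$ has a rational polyhedral fundamental domain on $\mc C^+$.
\end{lem}

\begin{proof}
Let $\Pi'\subseteq\mc C^+$ be a rational polyhedral cone of full dimension. By the Siegel property \cite[Theorem 3.8]{Loo14}, there are only finitely many sets $g\Pi\cap\Pi'$ with $g\in\Gamma$. Their union is closed and dense in $\Pi'$, hence equal to $\Pi'$. The last claim is \cite[Proposition 4.1 and Application 4.14]{Loo14}.
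\end{proof}

\section{Mori fibre spaces and bounded models}\label{sec:bounded}

In this section we show that every pseudoeffective $\Q$-divisor is generated by divisors of bounded degree on a bounded SQM. We do not use $(\mathrm M_n)$ here. The following proposition is the inductive step.

\begin{prop}\label{prop:mfs}
Let $X$ have dimension $n$ and an $\epsilon$-lc Calabi--Yau structure, and assume that $K_X\not\equiv0$. Let $L$ be a pseudoeffective $\Q$-divisor. Then there exist $s\in\Q_{\geq0}$, a variety $Z$ with a $\delta(n,\epsilon)$-lc Calabi--Yau structure, and a pseudoeffective $\Q$-divisor $L_Z$ on $Z$ with the following property.

For every SQM $Z'$ of $Z$ there exist an SQM $Y$ of $X$, a birational morphism $g\colon Y\to X'$ to a $\Q$-factorial variety and a Mori fibre space $h\colon X'\to Z'$ such that
\begin{equation}\label{eq:decomp}
L\equiv-sK_Y+g^*h^*L_Z+E,
\end{equation}
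where $E\geq0$ is $g$-exceptional.
\end{prop}

\begin{proof}
\emph{Step 1.} In this step we find a first Mori fibre space.

Since $-K_X$ is pseudoeffective and numerically nontrivial, there is a largest $s\geq0$ such that $L+sK_X$ is pseudoeffective. Let $s'>s$ be rational, and let $A$ be an ample $\Q$-divisor such that $L+A+s'K_X$ is not pseudoeffective. Apply Lemma \ref{lem:perturb} to $L+A$. For a suitable $0<u<1$, the divisor $K_X+u\Delta$ is $\Q$-linearly equivalent to a positive multiple of $L+A+s'K_X$. By \cite{BCHM10}, an MMP for it gives a birational contraction $X\dashrightarrow X_1$ and a Mori fibre space $X_1\to Z_1$.

The general fibre is an $\epsilon$-lc Fano variety. By \cite{Bir21a} it is covered by curves $C$ in the smooth locus of $X_1$ with $-K_{X_1}\cdot C$ bounded independently of $s'$. We have
$$s\leq\frac{L_{X_1}\cdot C}{-K_{X_1}\cdot C}<s',$$
and the middle term has a bounded denominator. So it equals $s$ when $s'$ is close to $s$. Hence $s\in\Q$, and $L_{X_1}+sK_{X_1}$ is numerically a pullback from $Z_1$.

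\step2 In this step we define $Z$, $L_Z$ and $E$.

For a prime divisor $P$ on $X$ which is vertical over $Z_1$, write $\ord_P|_{\C(Z_1)}=m_P\ord_{V(P)}$. As $\rho(X_1/Z_1)=1$, the map $P\mapsto V(P)$ is a bijection from the vertical prime divisors of $X_1$ to the prime divisors of $Z_1$. By Theorem \ref{thm:birkar}(a) we always have $a(V(P))\leq1$. Let $Z\to Z_1$ extract the finitely many exceptional divisors of the form $V(P)$.

For a prime divisor $V$ on $Z$ put $\psi^*V=\sum_{V(P)=V}m_PP$. This is the pullback to $X$ from any SQM of $Z$. By Step 1,
$$L+sK_X\equiv\psi^*L_Z+E,$$
where the horizontal components of $E$ are exceptional over $X_1$. After changing $L_Z$, we may assume that the vertical part of $E$ is effective and that over each $V$ there is a divisor $P_V$ which does not occur in $E$. Fix such divisors $P_V$. Let $\mc E$ be the finite set consisting of all other vertical prime divisors of $X$ and of the horizontal ones which are exceptional over $X_1$.

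\step3 In this step we construct $X'$ and $Y$.

Let $W$ be a log resolution which dominates $X$, $X_1$ and $Z'$ and to which $\bM$ descends, and let $B_W$ be the crepant boundary. Choose a $\Q$-divisor $F\geq0$ whose components are exactly the divisors in $\mc E$ and those exceptional over $X$, such that $B_W+F$ has coefficients in $[0,1)$. On the generic fibre over $Z'$, this boundary contains every divisor exceptional over $X_1$. Hence $B_W+F+\bM_W$ is big over $Z'$. By \cite[Lemma 4.4]{BZ16}, an MMP over $Z'$ for
$$K_W+B_W+F+\bM_W\sim_\Q F$$
ends with a good minimal model $h\colon X'\to Z'$.

Over an open subset of $Z'$, a rational function on $W$ with poles only along $F$ is constant on general fibres. It is then regular, since it has no pole along any $P_V$. So $F$ is its own relative fixed part, and the MMP contracts exactly the components of $F$. Counting divisors gives $\rho(X')-\rho(X_1)=\rho(Z')-\rho(Z_1)$, hence $h$ is a Mori fibre space.

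Let $g\colon Y\to X'$ extract $\mc E$. Then $Y$ is an SQM of $X$, the relation \eqref{eq:decomp} holds, and $E$ is $g$-exceptional. Pushing forward to $X'$ shows that $h^*L_Z$, and hence $L_Z$, is pseudoeffective. The restriction of $E$ to a very general fibre of $h\circ g$ is exceptional and pseudoeffective, hence effective. Therefore $E\geq0$.
\end{proof}

The varieties $X$ and $Z$ have birational MRC bases. If $K_X\equiv0$ and $X$ is not canonical, then extracting a divisor of negative discrepancy produces a variety to which the proposition applies. By iterating, we see that the MRC base is birational to a $\Q$-factorial terminal variety $Z_0$ with $K_{Z_0}\equiv0$, as claimed in the introduction.

\begin{setup}\label{setup}
From now on we fix such a variety $Z_0$, possibly a point, which satisfies the effective Cone Conjecture. A variety of Calabi--Yau type is \emph{admissible} if its MRC base is birational to $Z_0$.

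An \emph{$r$-frame} of $X$ is an SQM $Y$ together with a very ample divisor $H$ such that $H^{\dim X}\leq r$, and such that $N^1(X)_\R$ is spanned by effective Weil divisors $D\preceq rH$. We denote by $\Pi_r(H)$ the cone generated by the classes of all Weil divisors $D$ with $0\preceq D\preceq rH$. There are finitely many such classes, so $\Pi_r(H)$ is rational polyhedral.
\end{setup}

\begin{thm}\label{thm:frames}
There exists $r=r(n,\epsilon,Z_0)$ with the following property. Let $X$ be admissible of dimension $n$ with an $\epsilon$-lc Calabi--Yau structure. Then every pseudoeffective $\Q$-divisor $L$ on $X$ lies in $\Pi_r(H)$ for some $r$-frame $(Y,H)$.
\end{thm}

\begin{proof}
We use induction on $n$.

\step1 Assume that $K_X\equiv0$ and that $X$ is canonical. Then there is a birational contraction $\phi\colon Z_0\dashrightarrow X$. Let $E$ be its reduced exceptional divisor. Fix prime divisors $D_1,\dots,D_k$ on $Z_0$ which span $N^1(Z_0)_\R$ and generate a cone whose translates cover $\Eff(Z_0)$. By Lemma \ref{lem:looijenga}, these translates contain all rational pseudoeffective classes. After composing $\phi$ with an element of $\Bir(Z_0)$, we have $\phi^*L+E\equiv D:=\sum c_jD_j$ with $c_j\geq0$. The Negativity lemma gives $D=\phi^*\phi_*D+E\geq E$. Thus there are finitely many possibilities for $E$, and so for $X$ up to SQM. For each of them fix one polarised model. Since $L\equiv\sum c_j\phi_*D_j$, one value of $r$ works for all.

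\step2 Assume that $K_X\not\equiv0$, and apply Proposition \ref{prop:mfs}. By induction, $L_Z\in\Pi_{r'}(A)$ for an $r'$-frame $(Z',A)$ of $Z$ with $r'$ bounded. Let $Y\to X'\to Z'$ be the corresponding morphisms. Applying Theorem \ref{thm:birkar}(b) to $h$ and then to $g$, we obtain very ample divisors $H'\succeq h^*A$ and $H\succeq g^*H'$ of bounded degree. By \eqref{eq:degrees}, a bounded multiple of $H$ dominates $-K_Y$ and every $g$-exceptional prime divisor. By Theorem \ref{thm:birkar}(c), there is a bounded $I$ such that for every Weil divisor $D\preceq r'A$, the divisor $Ig^*h^*D$ is integral; it is dominated by $Ir'H$. The space $N^1(Y)_\R$ is spanned by $H$, the pullbacks from $Z'$ and the $g$-exceptional divisors. Hence $(Y,H)$ is an $r$-frame with $r$ bounded, and $L\in\Pi_r(H)$ by \eqref{eq:decomp}.

\step3 Assume that $K_X\equiv0$ and that $X$ is not canonical. Then $K_X\sim_\Q0$ and $X$ is uniruled. A general fibre of its MRC fibration is not canonical either. By Theorem \ref{thm:birkar}(e), there is a divisor $E$ over $X$ with discrepancy $-b\leq-1/I$, where $I$ is bounded. Extract $E$ and apply Step 2 to the pullback of $L$. We obtain a frame $(Y,H)$, and $bE\equiv-K_Y\preceq(n+1)H$. So the couples $(Y,E)$ form a bounded family, and it remains to contract $E$ in this family.

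By Noetherian induction we may shrink the base freely, and assume that the family has a log resolution $\mc W$ which is log smooth over the base. Let $\Delta$ be $(1-\epsilon/2)$ times the sum of the exceptional divisors and the transform of $E$. On each fibre arising from one of our couples, $K+\Delta$ is $\Q$-linearly equivalent to an effective divisor whose components are exactly the divisors exceptional over $X$. Hence $X$ is a good minimal model of that fibre. By \cite[Theorem 1.2]{HMX18}, $(\mc W,\Delta)$ has a good minimal model over the base, and after shrinking it induces minimal models of the fibres, possibly not $\Q$-factorial.

Thus $X$ is isomorphic in codimension one to a member of a bounded family, on which the pushforward of $H$ is dominated by a very ample divisor of bounded degree. Apply Theorem \ref{thm:birkar}(b) to a small $\Q$-factorialisation of this member. Pushing forward the generators of $\Pi_r(H)$ and the spanning divisors gives the result.
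\end{proof}

\section{Nonvanishing}\label{sec:nonvan}

The goal of this section is the following theorem, which we prove at its end.

\begin{thm}\label{thm:nonvan}
Assume $(\mathrm M_n)$. On an admissible variety of dimension at most $n$, the class of every pseudoeffective $\Q$-divisor is effective.
\end{thm}

\subsection{Slopes}

Let $Y$ be smooth and let $\alpha\in N_1(Y)_\Q$ be \emph{movable}, that is, nonnegative on effective divisors. We take degrees and slopes of torsion-free sheaves with respect to $\alpha$. Harder--Narasimhan filtrations exist, and $\mu_{\max}$ is additive on tensor products \cite{GKP16}. A sheaf is \emph{non-positive} if $\mu_{\max}\leq0$, and \emph{null} if in addition it has degree zero. The kernel and the image of a map from a null sheaf to a non-positive sheaf are null. A divisor $D$ is \emph{null} if $D\cdot\alpha=0$.

A \emph{fibration} on $Y$ is a dominant rational map $f\colon Y\dashrightarrow Z$ with irreducible general fibres. Its \emph{conormal sheaf} is the saturation of $f^*\Omega_Z$ in $\Omega_Y$. The fibration is \emph{null} if this sheaf is null.

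\begin{lem}\label{lem:CP}
Let $(Y,\Delta)$ be a log smooth klt pair with rational coefficients, and let $N$ be a nef $\Q$-divisor such that $K_Y+\Delta+N$ is pseudoeffective. Then $c_1(\mc S)\preceq K_Y+\Delta+N$ for every subsheaf $\mc S\subseteq\Omega_Y$.
\end{lem}

\begin{proof}
By a limit argument we may assume that $N$ is ample, and absorb it into $\Delta$. On an adapted cover, the pullback of $\mc S$ is a subsheaf of the orbifold cotangent bundle. The quotient has nonnegative degree on the pullback of every movable class by \cite[Theorem 1.3]{CP19}.
\end{proof}

\subsection{Seshadri constants}

Let $L$ be an ample $\Q$-divisor on a smooth variety $Y$ of dimension $d$, and let $y\in Y$ be very general. Denote by $B_s(y)$ the common zero locus of all sections of multiples $kL$ which have order greater than $ks$ at $y$. The \emph{successive minima} $\ve_1\geq\dots\geq\ve_d$ of $L$ are defined by
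$$\ve_i=\inf\{s\mid\operatorname{codim}_yB_s(y)<i\}.$$
We use the following facts from \cite[Sections 2 and 3]{AI20}; the last one is the differentiation lemma of \cite{EKL95,Nak05}.
\begin{enumerate}[\normalfont (S1)]
\item $\ve_d$ is the Seshadri constant $\ve(L)$ of $L$ at $y$.
\item $L^d\leq d!\,\ve_1\cdots\ve_d$.
\item If $V\ni y$ is a component of $B_s(y)$, then a section of $kL$ of order $i$ at $y$ has order at least $i-ks$ along $V$.
\end{enumerate}
It is known that a gap between the minima produces a fibration \cite{HK03,Nak05}. The point of the next lemma is that this fibration is null.

\begin{lem}\label{lem:gap}
Assume that $\Omega_Y$ is non-positive. Let $L_j$ be ample $\Q$-divisors such that $L_j\cdot\alpha$ and $1/\ve(L_j)$ are bounded, and $L_j^d/\ve(L_j)^d\to\infty$. Then there is a constant $C$ such that, for infinitely many $j$, there is a null fibration on $Y$ whose general fibre $V$ has dimension $0<e<d$ and satisfies
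$$L_j^e\cdot V\leq C\ve(L_j)^e.$$
It is preserved by every automorphism of $Y$ which fixes the $\Q$-linear equivalence class of $L_j$.
\end{lem}

\begin{proof}
We drop the index $j$ and write $\ve=\ve(L)$. After passing to a subsequence, each ratio $\ve_i/\ve$ is bounded or tends to infinity. Let $e$ be the number of bounded ratios and let $c$ bound them. Then $0<e<d$ by (S2). Put $m=\ve_{d-e}/2$. Then $m/\ve\to\infty$, and $B_s(y)$ has dimension $e$ at $y$ for $c\ve\leq s<2m$.

\step1 In this step we construct the fibration.

Let $V\ni y$ be an $e$-dimensional component of $B_{c\ve}(y)$, let $y'\in V$ be very general, and let $c\ve\leq s\leq m+c\ve$. By (S3) we have $B_s(y')\subseteq B_{s+c\ve}(y)$, and the latter set coincides with $V$ near $y'$. Hence so does $B_s(y')$. Therefore, near a very general point $y$ these sets are all equal to one smooth subvariety $V_y$, and $V_{y'}=V_y$ for very general $y'\in V_y$. The $V_y$ are thus the fibres of a fibration, which clearly has the stated invariance.

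For $i\leq d-e$, choose general effective divisors $D_i\sim_\Q L$ of multiplicity greater than $\ve_i/2$ at $y$. They intersect properly near $y$, and $D_i$ has multiplicity at least $\ve_i/4$ along $V$ by (S3). B\'ezout's inequality gives $L^d\geq(L^e\cdot V)\prod_{i\leq d-e}(\ve_i/4)$. Together with (S2), this bounds $L^e\cdot V$ as required.

\step2 Let $\rho_k$ be the codimension in $H^0(Y,kL)$ of the space of sections of order at least $km$ at $y$. In this step we show that, for $k\to\infty$ in an arithmetic progression,
\begin{equation}\label{eq:rho}
\rho_k\geq(1-o(1))\,k^dm^{d-e}(\ve/2)^e/d!.
\end{equation}

Take local coordinates at $y$ such that $d-e$ of them define $V$. Let $v$ be the monomial valuation giving these the weight $1/m$ and the others the weight $2/\ve$. For a suitable $k_0$, there are $d-e$ sections of $k_0L$ of order greater than $k_0(m+c\ve)$ at $y$ and $e$ sections of order greater than $k_0\ve/2$, which together generate an $\mathfrak m_y$-primary ideal $\mathfrak q\subseteq\OO_y$. By (S3) we have $v(\mathfrak q)\geq k_0$. Choose a multiple $k_1$ of $k_0$ such that $H^0(Y,k_1L)$ surjects onto $\OO_y/\mathfrak q$. We may assume that $k_0L$ is free. For $k=k_1+\ell k_0$, the space $H^0(Y,kL)$ then surjects onto $\OO_y/\mathfrak q^\ell$, and hence onto $\OO_y/\{v\geq k-k_1\}$. Sections of order at least $km$ map to zero there, which gives \eqref{eq:rho}.

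\step3 In this step we show that the conormal sheaf $\mc N$ is null.

Assume that $\deg\mc N=-\gamma<0$. As $\alpha$ is rational, $\gamma$ is bounded away from zero independently of $j$. Let $\mc N/\mc N'$ be the last Harder--Narasimhan quotient of $\mc N$. The maximal slopes of $\mc N'$, $\mc N/\mc N'$ and $\Omega_Y/\mc N$ are at most $0$, $-\gamma/d$ and $\gamma$. Thus, in codimension one, $\Sym^i\Omega_Y$ is filtered by the sheaves
\begin{equation}\label{eq:pieces}
\Sym^a\mc N'\otimes\Sym^b(\mc N/\mc N')\otimes\Sym^l(\Omega_Y/\mc N),\qquad a+b+l=i,
\end{equation}
ordered first by $l$, and these have maximal slope at most $(l-b/d)\gamma$.

Filter the trivial bundle $H^0(Y,kL)\otimes\OO_Y$ by the order of vanishing at the variable point. The graded pieces are subsheaves $\mc G_i\subseteq\Sym^i\Omega_Y\otimes\OO_Y(kL)$. Those with $i<km$ filter a quotient of the trivial bundle, so their total degree is nonnegative. Their total rank is $\rho_k$.

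By (S3), only pieces \eqref{eq:pieces} with $l\leq ck\ve$ contribute to $\mc G_i$. For $\eta>0$, those which also satisfy $i<km$ and $b\leq\eta km$ have total rank at most $(1+o(1))\eta c^ek^dm^{d-e}\ve^e$. By \eqref{eq:rho}, this is at most $\rho_k/2$ for some $\eta$ depending only on $c$ and $d$. Therefore
$$0\leq\sum_{i<km}\deg\mc G_i\leq k\rho_k\Big(L\cdot\alpha+c\ve\gamma-\frac{\eta m\gamma}{2d}\Big).$$
This is impossible for large $j$, since $m/\ve\to\infty$ and $m\to\infty$.
\end{proof}

\subsection{The Frobenius determinant}

Let $X$ be smooth of dimension $d\geq2$ and let $N$ be a nef Cartier divisor. The subscripts $1$ and $2$ denote pullbacks from the factors of $X\times X$. Let
$$\pi\colon P=\mathbb P\big(\OO(N_1)\oplus\OO(N_2)\big)\to X\times X$$
be the bundle of quotient lines, with its nef tautological class $\xi$. The method of the following proof is that of \cite{Ope26a}.

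\begin{lem}\label{lem:frob}
Let $L$ be an ample $\Q$-divisor on $X$ and let $q\in\Q_{>0}$. Assume that $L-qN$ is nef, that $4^dL^d<1/2$, and that $c_1(\mc S)\cdot L^{d-1}<L^d/d$ for all subsheaves $\mc S\subseteq\Omega_X$. If $\mc L=q\xi+L_1+L_2$ satisfies $\ve(\mc L)>2d+1$, then $\ve(L)^{d-1}\leq6L^d$.
\end{lem}

\begin{proof}
\emph{Step 1.} We first pass to positive characteristic. By the Mehta--Ramanathan theorem, there is a smooth complete intersection curve $C$ of members of some very ample system $|\ell L|$ such that the twisted bundle $T_X\langle L/d\rangle|_C$ is ample. Choose $k_0$ such that $k_0L$ and $k_0q$ are integral and $k_0\mc L$ separates $(2d+1)k_0$-jets at a general point $z\in P$. Fix a rational $0<\ve'<\ve(L)$, so that $L-\ve'E$ is ample on the blowup of a general point. These are open conditions. Hence they hold on reductions over algebraically closed fields of all large characteristics $p$, and we work on such a reduction.

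Let $k$ be a multiple of $k_0$ with $p\leq k<p+k_0$. Put $G=kL$ and $G'=kL+kqN$. With $F$ the Frobenius morphism, put $\mc E=F_*\OO(G)$, $\mc E'=F_*\OO(G')$ and $R=p^{2d}$.

\step2 In this step we show that $h^0(X,\mc E\otimes\mc E')\leq R/2$ for large $p$.

We have $\mc E\otimes\mc E'=F_*(F^*\mc E\otimes\OO(G'))$. The bundle $F^*\mc E$ has rank $p^d$, and it is filtered by subbundles of $\Omega_X^{\otimes i}\otimes\OO(G)$ with $i\leq d(p-1)$, see \cite[Theorem 3.7]{Sun08}. Tensor powers of $T_X\langle L/d\rangle|_C$ are nef, so $F^*\mc E\otimes\OO(G')|_C$ has maximal slope at most $4kL\cdot C$. Now filter the sections by their order of vanishing along $C$, whose conormal bundle is $\OO_C(-\ell L)^{\oplus(d-1)}$. Only orders at most $4k/\ell$ contribute, so
$$h^0(X,\mc E\otimes\mc E')\leq p^d\,(4k/\ell+1)^{d-1}(4k\ell^{d-1}L^d+1)=(4^dL^d+o(1))R.$$

\step3 In this step we construct the determinant.

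Write $z=(x_1,x_2,u_0)$, where $u$ is a fibre coordinate. The space
$$H^0(P,k\mc L)=\bigoplus_{a=0}^{kq}H^0(X,G+aN)\otimes H^0(X,G'-aN)\,u^a$$
separates $(2d+1)p$-jets at $z$. So it surjects onto the quotient of $\OO_z$ by $\mathfrak m_{x_1}^{[p]}$, $\mathfrak m_{x_2}^{[p]}$ and $u^p-u_0^p$. This quotient is graded by the exponent of $u$ modulo $p$, and its degree zero part is the fibre of $\mc E\boxtimes\mc E'$ at $(x_1,x_2)$. Hence the summands with $p\mid a$ contain sections
$$s_i\in H^0\big(X\times X,(\mc E\boxtimes\mc E')\otimes\OO(j_iN_1-j_iN_2)\big),\qquad 0\leq j_i\leq kq/p,$$
for $1\leq i\leq R$, whose determinant is not zero.

On the diagonal all the $s_i$ become sections of $\mc E\otimes\mc E'$. By Step 2, their matrix has corank at least $R/2$ at each point of the diagonal. Restrict the determinant to $X\times\{x\}$ for general $x$. We get an effective divisor $\Gamma$ with $\operatorname{mult}_x\Gamma\geq R/2$. Since $c_1(\mc E)\equiv p^{d-1}(G+\frac{p-1}2K_X)$, we have
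$$\Gamma\equiv R\Big(\frac kpL+\frac{p-1}{2p}K_X\Big)+\Big(\sum j_i\Big)N.$$
For large $p$ this gives $(\ve')^{d-1}R/2\leq\Gamma\cdot L^{d-1}\leq3RL^d$. Now let $\ve'\to\ve(L)$.
\end{proof}

\subsection{Proof of nonvanishing}

The following is the main technical result of the section.

\begin{prop}\label{prop:null}
Assume $(\mathrm M_n)$. Let $U$ be a smooth uniruled variety of dimension at most $n$, and let $\alpha\in N_1(U)_\Q$ be a movable class for which $\Omega_U$ is non-positive. Assume that some birational morphism $U\to U_0$ contracts all null prime divisors. Then every null nef $\Q$-divisor on $U$ is numerically trivial.
\end{prop}

\begin{proof}
Let $\phi\colon U\dashrightarrow X$ be a dominant rational map to a smooth variety. The rule $D\mapsto\phi^*D\cdot\alpha$ defines a rational movable class on $X$, which we also denote by $\alpha$. Pulling back forms shows that $\Omega_X$ is non-positive. Moreover, $X$ has only finitely many null prime divisors.

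Assume that the proposition fails. Choose $\phi$ with $d=\dim X$ minimal such that $X$ carries a null nef Cartier divisor $N\not\equiv0$. Such a divisor is not big.

\step1 In this step we choose polarisations.

Run an MMP for $K_X+(2d+1)N$. It is $N$-trivial. It cannot end with a Mori fibre space, since $N$ would descend to the base, contradicting the minimality of $d$. So by $(\mathrm M_n)$ we may assume that it ends with a minimal model $X_{\min}$. After replacing $X$ by a common resolution,
$$K_X+(2d+1)N\sim_\Q N'+E,$$
where $N$ and $N'$ are nef and pulled back from $X_{\min}$, and $E\geq0$ is exceptional over $X_{\min}$. Since $K_X\cdot\alpha\leq0$, the divisor $N'$ is null. Replace $N$ by a Cartier multiple of $N+N'$. Then Lemma \ref{lem:CP} gives $c_1(\mc S)\preceq N+E$ for all $\mc S\subseteq\Omega_X$.

Let $\nu$ be the numerical dimension of $N$, so that $0<\nu<d$. Let $A$ be the pullback of an ample Cartier divisor on $X_{\min}$. For integers $t\gg0$ put
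$$L_t=tN+A+A_t\qquad\text{and}\qquad w=t^{\nu/d},$$
where $A_t$ is a sufficiently small ample $\Q$-divisor. Then $L_t\cdot\alpha$ and $1/\ve(L_t)$ are bounded, and
\begin{equation}\label{eq:Lt}
L_t^d\asymp w^d,\qquad c_1(\mc S)\cdot L_t^{d-1}\leq2L_t^d/t\quad\text{for all }\mc S\subseteq\Omega_X.
\end{equation}
Here and below, implied constants are independent of $t$. Note that $w\to\infty$ and $t/w\to\infty$.

\step2 Let $f\colon X\dashrightarrow Z$ be a null fibration whose general fibre $W$ has dimension $0<e<d$. In this step we show that
\begin{equation}\label{eq:big}
L_t^e\cdot W\geq w^d.
\end{equation}
It suffices to show that the numerical dimension $\nu'$ of $N|_W$ equals $\nu$, because then $N^\nu\cdot A^{e-\nu}\cdot W$ is a positive integer.

We may assume that $Z$ is smooth and that the graph $X'\subseteq X\times Z$ is flat over $Z$. Let $H$ be ample on $X$, let $G=uN+H$ for a positive integer $u$, and put $\mc E=f_*\OO_{X'}(kG)$ for $k\gg0$. Work on a resolution of $X'$ with the pullback of $\alpha$. Let $\mc S$ be the maximal destabilising subsheaf of $f^*\mc E$, and let $\mc N$ be the conormal sheaf of $f$. Since $\mc N$ is null, $\Omega/\mc N$ is non-positive. So the map $\mc S\to(f^*\mc E/\mc S)\otimes(\Omega/\mc N)$ given by differentiation along the fibres vanishes generically. On a general fibre, $\mc S$ is thus generated by a nonzero subspace of $H^0(W,kG)$. Hence the evaluation $\mc S\to\OO(kG)$ is nonzero, and $\mu(f^*\mc E)\leq kG\cdot\alpha$. Letting $k\to\infty$, the Riemann--Roch theorem gives
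$$f^*f_*(G^{e+1})\cdot\alpha\leq(e+1)(G^e\cdot W)(H\cdot\alpha)=O(u^{\nu'}).$$
All the classes $f_*(N^i\cdot H^{e+1-i})$ are nef by flatness. Therefore $N_Z=f_*(N^{\nu'+1}\cdot H^{e-\nu'})$ satisfies $f^*N_Z\cdot\alpha=0$. By the Negativity lemma, $N_Z$ is also null for the class induced on $Z$ directly from $U$. The minimality of $d$ gives $N_Z\equiv0$.

Let $H_Z$ be ample on $Z$, and let $X''\subseteq X'$ be cut out by $e-\nu'$ general members of a multiple of $H$. On $X''$, consider the numbers $a_i=N^{\nu'+i}\cdot f^*H_Z^{d-e-i}$. We have $a_0>0$ and $a_1=0$, so $a_i=0$ for all $i>0$ by the Khovanskii--Teissier inequalities. Thus $N+f^*H_Z$ is nef and big on $X''$, and $N^{\nu'+1}\cdot(N+f^*H_Z)^{d-e-1}\cdot X''=0$. It follows that $N^{\nu'+1}\cdot H^{d-\nu'-1}=0$, that is, $\nu=\nu'$.

\step3 In this step we produce a null fibration on $P$.

We have $\ve(L_t)\asymp w$: otherwise Lemma \ref{lem:gap} would give null fibrations with $L_t^e\cdot W=O(w^e)$, contradicting \eqref{eq:big}. Put $\mc L_t=t\xi+(L_t)_1+(L_t)_2$. Fix a small $\lambda>0$, and apply Lemma \ref{lem:frob} to $L=\theta L_t$ and $q=\theta t$, where $\theta$ is rational and close to $\lambda/w$. Its assumptions on $L$ hold for large $t$ by \eqref{eq:Lt}. Its conclusion fails for small $\lambda$, because $\ve(L)\asymp\lambda$ and $L^d\asymp\lambda^d$. Hence
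$$\ve(\mc L_t)=O(w),\qquad\text{while}\qquad\mc L_t^{2d+1}\geq t\,(L_t^d)^2\asymp tw^{2d}.$$

Give $X\times X$ the class $\alpha\times\mathrm{pt}+\mathrm{pt}\times\alpha$, and lift it to the class on $P$ which vanishes on $\xi$. This class is movable, and the two coordinate sections $S_0,S_\infty$ of $\pi$ are null. We have $\Omega_P(\log(S_0+S_\infty))=\pi^*\mc J$, where
$$0\to\Omega_1\oplus\Omega_2\to\mc J\to\OO\to0$$
is the Atiyah extension of $N_1-N_2$. On a slice $X\times\{x\}$ we have $\mc J\simeq J\oplus\OO^{\oplus d}$, where $0\to\Omega_X\to J\to\OO_X\to0$ is the Atiyah extension of $N$, and similarly on $\{x\}\times X$. So $\mc J$ is non-positive, and a subsheaf of it is null exactly when it is null on general slices of both kinds. A saturated $\mathbb G_m$-invariant subsheaf of $\pi^*\mc J$ is a pullback. Applying this to the maximal destabilising subsheaf, we see that $\Omega_P$ is non-positive.

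For infinitely many $t$, Lemma \ref{lem:gap} now gives a $\mathbb G_m$-invariant null fibration on $P$, with fibres $V$ of dimension $e>0$ and $\mc L_t^e\cdot V=O(w^e)$. Its conormal sheaf corresponds to a null subsheaf $\mc N\subseteq\mc J$. If $V$ contained the fibres of $\pi$, then $\mc L_t^e\cdot V\geq t\,\ve(L_t)^{e-1}$, which is impossible for large $t$. So $\mc N\to\OO$ is nonzero. The images $\overline V=\pi(V)$ have dimension $e$, and they are the fibres of a fibration on $X\times X$ with the null conormal sheaf $\overline{\mc N}=\mc N\cap(\Omega_1\oplus\Omega_2)$.

\step4 In this step we find a null subsheaf $\mc R\subseteq J$ of rank one which maps nontrivially to $\OO_X$.

Consider the projection of a very general $\overline V$ to either factor. The product of the $L_t$-degrees of its image and of its general fibre is $O(w^e)$. Each of the two degrees is at least the corresponding power of $\ve(L_t)\asymp w$. Hence, if $W$ is the image or a component of a general fibre, then
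\begin{equation}\label{eq:small}
L_t^{\dim W}\cdot W=O(w^{\dim W}).
\end{equation}

On a very general slice $X\times\{x\}$, the image of $\overline{\mc N}$ in $\Omega_1$ is null. Generically it is the conormal sheaf of the fibration cut out on the slice by the varieties $\overline V$. By \eqref{eq:big} and \eqref{eq:small}, the fibres of this fibration have dimension $0$ or $d$. In the second case the image of $\overline{\mc N}$ is zero, and we take for $\mc R$ the image of $\mc N$ in $J$. The same applies to the other factor. So we may assume that both projections are generically finite on $\overline V$.

The sheaf $\overline{\mc N}\cap\Omega_1$ is null. Its restriction to a general slice $\{x\}\times X$ is a null subsheaf of a trivial bundle. Its Pl\"ucker coordinates are proportional, since $X$ has only finitely many null prime divisors. Therefore $\overline{\mc N}\cap\Omega_1$ is generically the pullback of a null subsheaf of $\Omega_X$. At a general point, it is the conormal space of the image of $\overline V$ in the first factor. So these images are the fibres of a null fibration on $X$, and \eqref{eq:big} and \eqref{eq:small} give $e=d$. Then $\overline{\mc N}\to\Omega_2$ is generically an isomorphism, and we take for $\mc R$ the kernel of $\mc N|_{X\times\{x\}}\to\OO^{\oplus d}$.

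\step5 We now obtain a contradiction. Since $\mc R$ is null, the map $\mc R\to\OO_X$ is an isomorphism in codimension one away from the null divisors. So $\OO_X(N)$ has an algebraic connection with poles only along null divisors. Pull it back to a resolution of $\phi$. All the poles are then exceptional over $U_0$. Hence the pullback of $N$ has degree zero on a general complete intersection curve of $U_0$. As this pullback is nef, it is numerically trivial, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonvan}]
We use induction on $d=\dim X$. If $K_X\equiv0$ and $X$ is canonical, the claim was shown in Step 1 of the proof of Theorem \ref{thm:frames}. If $K_X\equiv0$ and $X$ is not canonical, we extract a divisor of negative discrepancy. So we may assume that $K_X\not\equiv0$. By Proposition \ref{prop:mfs} and induction, every pseudoeffective $\Q$-divisor $L$ satisfies
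\begin{equation}\label{eq:induct}
L\equiv-sK_X+E\quad\text{for some }s\geq0\text{ and }E\geq0.
\end{equation}
It remains to show that the class of $D=-K_X$ is effective.

Choose an admissible $X$ of dimension $d$ for which this fails, with minimal Picard number. It is uniruled. Running an MMP for $(X,(1+\lambda)B,(1+\lambda)\bM)$ with small $\lambda>0$, we may assume that $D$ is nef. Let $0<\nu<d$ be its numerical dimension, let $A$ be ample, and put $\alpha=D^\nu\cdot A^{d-\nu-1}$.

Suppose that $R\cdot\alpha=0$ for some prime divisor $R$. For $m\gg0$, the divisor $G=R+mD$ has a terminating MMP, and this MMP is $D$-trivial. By minimality it contracts no divisor. So $G\in\overline{\Mov}(X)$ and $G\cdot\alpha=0$. Siu's inequality states that $H-G'$ is big if $H$ and $G'$ are nef and $H^d>dH^{d-1}\cdot G'$. It also holds for movable $G'$, as one sees by resolving the base loci of mobile approximations. We have
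$$(tD+A)^d\asymp t^\nu\qquad\text{and}\qquad(tD+A)^{d-1}\cdot G=O(t^{\nu-1}).$$
Hence for a small rational $\eta>0$ the divisor $tD+A-\eta tG$ is big for all large $t$, and $D-\eta G$ is pseudoeffective. By \eqref{eq:induct} we get $(1-\eta m-s)D\equiv\eta R+E$. So the class of $D$ is effective, a contradiction.

Thus $\alpha$ is positive on all prime divisors. Let $\mu\colon U\to X$ be a log resolution, equipped with the class $\mu^*\alpha$. As $X$ is klt, there is an exceptional klt boundary $\Delta$ such that $K_U+\Delta+\mu^*D$ is effective and exceptional. By Lemma \ref{lem:CP}, the sheaf $\Omega_U$ is non-positive. Proposition \ref{prop:null} gives $D\equiv0$, a contradiction.
\end{proof}

\section{Finiteness of orbits}\label{sec:orbits}

In this section $(X,B+M)$ is a very general klt Calabi--Yau generalised pair of dimension $n$. We prove the following result, which is the only place where we use that the pair is very general.

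\begin{thm}\label{thm:orbits}
For each $r$, the classes $[H]$ of the $r$-frames $(Y,H)$ of $X$ lie in finitely many orbits of $\sPs(X,B)$.
\end{thm}

Neither the group nor Definition \ref{dfn:vg} depends on the coefficients of $B$. By Lemma \ref{lem:rational} we may thus assume that $B$ is a $\Q$-divisor and that $M=-(K_X+B)$. This gives a Calabi--Yau structure whose log discrepancies are those of $(X,B)$.

Let $\mu\colon\widetilde X\to X$ extract all exceptional divisors $E_i$ with $a(E_i)\leq1$, and let $\widetilde B$ be the crepant boundary. Every SQM of $\widetilde X$ is terminal. Let $\Sigma$ be the labelled collection of the $E_i$ and of the components of $B$. Finally, let $\tau$ be the least transcendence degree of an algebraically closed subfield of $\C$ over which $X$ and the components of $B$ can be defined.

A flat projective morphism $\mc Y\to T$ to a smooth pointed curve $(T,0)$ is a \emph{good family} if:
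\begin{enumerate}[\normalfont (i)]
\item $Y_0$ is an SQM of $\widetilde X$, and restrictions of divisors on $\mc Y$ span $N^1(Y_0)_\R$;
\item each member of $\Sigma$ is the restriction of a chosen prime divisor on $\mc Y$, so that $\widetilde B$ extends to a divisor $\widetilde{\mc B}$;
\item there are a sub-pair $(\mc W,\mc B_{\mc W})$, projective and log smooth over $T$, and a birational contraction $\mc W\dashrightarrow\mc Y$ which takes $\mc B_{\mc W}$ to $\widetilde{\mc B}$, such that $\bM$ descends to $W_0$ and $\mc B_{\mc W}|_{W_0}$ is the crepant boundary.
\end{enumerate}

\begin{lem}\label{lem:good}
A very general fibre $(Y_t,\Sigma_t)$ of a good family can be defined over an algebraically closed field of transcendence degree at most $\tau$.
\end{lem}

\begin{proof}
We transform the family into a deformation of $(X,B)$, in the manner of \cite{dFH11}. We shrink $T$ around $0$ freely. Since $Y_0$ is terminal and $\Q$-factorial, every divisor on $\mc Y$ is $\Q$-Cartier near $Y_0$ \cite[Proposition 3.1]{dFH11}.

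Let $\mc G$ be a divisor which is nef and big on $Y_0$. By Lemma \ref{lem:perturb} and base change, it is semiample over $T$, and its ample model has the ample model of $\mc G|_{Y_0}$ as its central fibre. Two such divisors with the same ample model on $Y_0$ have the same ample model near $0$, as one sees by considering their sum.

\step1 In this step we reduce to the case $Y_0=\widetilde X$.

The MMP for the transform of an ample divisor on $\widetilde X$ decomposes $Y_0\dashrightarrow\widetilde X$ into finitely many flips. It suffices to extend one such flip $Y_0\to V\leftarrow Y'$ to a small modification of $\mc Y$, since the result is again a good family. Let $\mc G$ extend the pullback of an ample class on $V$. Its ample model $\mc Y\to\mc V$ is small. Let $\mc D$ be a divisor whose restriction to $Y_0$ is anti-ample over $V$.

The divisor $\mc M=-(K_{\mc W}+\mc B_{\mc W})$ is nef on $W_0$, and ampleness is an open condition. So the proof of Lemma \ref{lem:perturb} applies to $\mc Y$ with the nef part $\mc M$. We use it for $\mc D+m\mc G$ with $m\gg0$, choosing $\Gamma$ so that it does not contain the transform of $Y_0$. We obtain $\Delta\geq0$ such that $K_{\mc Y}+\Delta\sim_\Q\lambda\mc D$ over $\mc V$, and such that the log discrepancies of $(Y_0,\Delta|_{Y_0})$ are at least $(1-\eta)a(E)$. For small $\eta$ this pair is klt and terminal. By inversion of adjunction, $(\mc Y,Y_0+\Delta)$ is plt.

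Let $\mc Y^+$ be the ample model of $K_{\mc Y}+\Delta$ over $\mc V$, which exists by \cite{BCHM10}. The pair $(\mc Y^+,Y_0^++\Delta^+)$ is plt, so $Y_0^+$ is normal. Discrepancies do not decrease from $(Y_0,\Delta|_{Y_0})$ to $Y_0^+$ with its different, and the different is effective. As the first pair is terminal, $Y_0^+\to V$ contracts no divisor. Since the transform of $\mc D$ is ample over $\mc V$, we conclude that $Y_0^+=Y'$.

\step2 Denote by $\widetilde{\mc X}$ the good family with central fibre $\widetilde X$ obtained in Step 1. In this step we contract it to a deformation of $(X,B)$.

Let $\mc G$ extend the pullback of an ample class on $X$, and let $\widetilde{\mc X}\to\mc X$ be its ample model. The central fibre of $\mc X$ is $X$. The extensions $\mc E_i$ of the $E_i$ are contracted, because $\mc G^{n-1}\cdot E_i=0$ and intersection numbers are constant in families. For each divisor $\mc D$ on $\widetilde{\mc X}$, some $\mc D+\sum c_i\mc E_i+m\mc G$ restricts to the pullback of an ample class on $X$. It is therefore a pullback from $\mc X$. Thus every divisor on $\mc X$ is $\Q$-Cartier near $X$, and the same holds after any finite base change. Hence $\mc X$ is a deformation in the sense of Definition \ref{dfn:vg}. The same argument shows that $K_{\widetilde{\mc X}}+\widetilde{\mc B}$ is the pullback of $K_{\mc X}+\mc B$.

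\step3 Since $(X,B+M)$ is very general, a very general fibre $(X_t,B_t)$ is conjugate to $(X,B)$. So it is defined over an algebraically closed field $k$ of transcendence degree $\tau$. By Step 2, the divisors on $Y_t$ which are exceptional over $X_t$ have log discrepancy at most $1$ for $(X_t,B_t)$. They can therefore be extracted over $k$, on a model which is isomorphic to $Y_t$ in codimension one and which contains $\Sigma_t$. The variety $Y_t$ is the ample model of a big numerical class on this model. N\'eron--Severi groups do not change under extensions of algebraically closed fields, so $(Y_t,\Sigma_t)$ is defined over $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orbits}]
Assume that there is an infinite sequence of $r$-frames $(Y_j,H_j)$ whose classes lie in distinct orbits.

\step1 In this step we put the frames into one family.

Let $\widetilde Y_j\to Y_j$ extract the $E_i$. By Theorem \ref{thm:birkar}(b), the $\widetilde Y_j$ carry very ample divisors of bounded degree which dominate the pullbacks of the $H_j$. The members of $\Sigma$ have bounded degree by \eqref{eq:degrees}, since $\widetilde B\preceq-K_{\widetilde Y_j}$. By the definition of a frame, $N^1(\widetilde Y_j)_\R$ is spanned by effective Weil divisors of bounded degree. By Theorem \ref{thm:birkar}(d), the nef part descends to bounded log resolutions $W_j\to\widetilde Y_j$. The coefficients of the crepant boundaries on the $W_j$ are smaller than $1$ and have bounded denominators. They are bounded from below because $a(E)\leq a(E,\widetilde Y_j,0)$.

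All these data, together with the pullbacks of the $H_j$, are thus parametrised by a scheme of finite type over $\overline\Q$. After passing to a subsequence, they are the fibres over points $t_j\in S(\C)$, where $S$ is an irreducible $\overline\Q$-variety none of whose proper closed subsets contains infinitely many $t_j$. We may shrink $S$ and replace it by a finite cover. So we may assume that all the families are flat, that the prime divisors involved have integral fibres, and that the resolutions are log smooth over $S$.

\step2 In this step we show that the family depends on at most $\tau$ parameters.

Call a complex point of a $\overline\Q$-variety \emph{generic} if it lies over the generic point. Take an irreducible curve in $S_\C$ through $t_1$ and a generic point. Over its normalisation we get a good family, and very general points of the curve are generic. By Lemma \ref{lem:good}, the fibre $(\widetilde Y_t,\Sigma_t)$ over some generic point $t$ is defined over an algebraically closed field of transcendence degree at most $\tau$. So is the numerical class of $H_t$.

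By spreading out, we find $\overline\Q$-varieties $S'$ and $U$ with $\dim U\leq\tau$, dominant morphisms $S\leftarrow S'\to U$, and a family over $U$, such that the two families of triples $(\widetilde Y,\Sigma,[H])$ become isomorphic over $S'$. For large $j$ the point $t_j$ lifts to $S'$. Hence $(\widetilde Y_j,\Sigma,[H_j])$ is the fibre over a point $u_j\in U(\C)$.

\step3 The variety $X$ is the ample model of a big class on $\widetilde Y_j$. Thus $(X,B)$ can be defined over the algebraic closure of $\overline\Q(u_j)$. By the definition of $\tau$, this field has transcendence degree at least $\tau$, so $u_j$ is generic. Any two generic points of $U$ are conjugate under $\Aut(\C/\overline\Q)$. Therefore, for large $i$ and $j$ there is a semilinear isomorphism $\widetilde Y_i\to\widetilde Y_j$ which fixes the labels of $\Sigma$ and takes $[H_i]$ to $[H_j]$. It defines an element of $\sPs(X,B)$, contradicting the choice of the sequence.
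\end{proof}

\section{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}

Theorem \ref{thm:A} is the case of Theorem \ref{thm:B} in which $Z_0$ is a point.

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Lemma \ref{lem:rational}, the variety $X$ is admissible. Put $\Gamma=\sPs(X,B)$.

\step1 We first treat the effective cone. Let $r$ be as in Theorem \ref{thm:frames}. By Theorem \ref{thm:orbits}, there are $r$-frames $(Y_1,H_1),\dots,(Y_k,H_k)$ which represent all the orbits. The cone $\Pi=\sum_i\Pi_r(H_i)$ is rational polyhedral, and $\Pi\subseteq\Eff(X)$ by Theorem \ref{thm:nonvan}. We have $g\Pi_r(H)=\Pi_r(gH)$ for $g\in\Gamma$, so $\Gamma\cdot\Pi$ contains every rational pseudoeffective class by Theorem \ref{thm:frames}. By Lemma \ref{lem:looijenga} applied to the big cone, $\Gamma\cdot\Pi=\Eff(X)$, and $\Gamma$ has a rational polyhedral fundamental domain on $\Eff(X)$.

\step2 Next we treat the movable cone. By Lemma \ref{lem:geography}, there are finitely many SQMs $X_1,\dots,X_l$ of $X$ such that the rational polyhedral cones $\Pi_i=\Pi\cap\Nef(X_i)$ cover $\Pi'=\Pi\cap\overline{\Mov}(X)$. The convex cone $\Pi'$ is therefore rational polyhedral, and $\Gamma\cdot\Pi'=\Mov^e(X)$ by Step 1. Lemma \ref{lem:looijenga} now gives (b).

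Let $Y$ be an SQM of $X$ and let $x$ be an ample class on $Y$. Then $gx\in\Pi_i$ for some $g\in\Gamma$ and some $i$. A class which is ample on one SQM is nef on no other, so $g\Amp(Y)=\Amp(X_i)$. This proves (c).

\step3 Finally we treat the nef cone. For each $i$ such that $\Amp(X_i)$ lies in the orbit of $\Amp(X)$, choose $g_i\in\Gamma$ with $g_i\Amp(X_i)=\Amp(X)$. Let $\Pi''\subseteq\Nef^e(X)$ be the sum of the corresponding cones $g_i\Pi_i$. If $x$ is ample on $X$ and $gx\in\Pi_i$, then $g_ig\in\sAut(X,B)$ and $g_igx\in\Pi''$. By Lemma \ref{lem:looijenga}, the group $\sAut(X,B)$ has a rational polyhedral fundamental domain on
$$\Amp(X)^+=\sAut(X,B)\cdot\Pi''\subseteq\Nef^e(X).$$
The reverse inclusion $\Nef^e(X)\subseteq\Amp(X)^+$ follows from Lemma \ref{lem:geography}. This proves (a).
\end{proof}

\begin{thebibliography}{LMPTX23}

\bibitem[AI20]{AI20} F.~Ambro and A.~Ito, \emph{Successive minima of line bundles}, Adv. Math. \textbf{365} (2020), 107045.

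\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~D.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[Bir21a]{Bir21a} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021).

\bibitem[Bir21b]{Bir21b} C.~Birkar, \emph{Boundedness and volume of generalised pairs}, arXiv:2103.14935.

\bibitem[Bir23]{Bir23} C.~Birkar, \emph{Singularities on Fano fibrations and beyond}, arXiv:2305.18770.

\bibitem[Bir24]{Bir24} C.~Birkar, \emph{Boundedness of Fano type fibrations}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{57} (2024).

\bibitem[BZ16]{BZ16} C.~Birkar and D.-Q.~Zhang, \emph{Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs}, Publ. Math. IH\'ES \textbf{123} (2016).

\bibitem[CP19]{CP19} F.~Campana and M.~P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES \textbf{129} (2019).

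\bibitem[dFH11]{dFH11} T.~de Fernex and C.~D.~Hacon, \emph{Deformations of canonical pairs and Fano varieties}, J. Reine Angew. Math. \textbf{651} (2011).

\bibitem[EKL95]{EKL95} L.~Ein, O.~K\"uchle and R.~Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995).

\bibitem[Fil20]{Fil20} S.~Filipazzi, \emph{On a generalized canonical bundle formula and generalized adjunction}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{21} (2020).

\bibitem[GKP16]{GKP16} D.~Greb, S.~Kebekus and Th.~Peternell, \emph{Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016).

\bibitem[GLSW]{GLSW} C.~Gachet, H.-Y.~Lin, I.~Stenger and L.~Wang, \emph{The effective cone conjecture}, arXiv:2406.07307.

\bibitem[HJ25]{HJ25} J.~Han and C.~Jiang, \emph{Total Cartier index of a bounded family}, arXiv:2503.23968.

\bibitem[HK03]{HK03} J.-M.~Hwang and J.~Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. \textbf{325} (2003).

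\bibitem[HL22]{HL22} J.~Han and Z.~Li, \emph{Weak Zariski decompositions and log terminal models for generalized pairs}, Math. Z. \textbf{302} (2022).

\bibitem[HMX18]{HMX18} C.~D.~Hacon, J.~McKernan and C.~Xu, \emph{Boundedness of moduli of varieties of general type}, J. Eur. Math. Soc. \textbf{20} (2018).

\bibitem[Jet26]{Jet26} \emph{Jet estimates and canonical non-vanishing -- A survey}, arXiv:2612.21064.

\bibitem[LMPTX23]{LMPTX23} V.~Lazi\'c, S.~Matsumura, Th.~Peternell, N.~Tsakanikas and Z.~Xie, \emph{The Nonvanishing problem for varieties with nef anticanonical bundle}, Doc. Math. \textbf{28} (2023).

\bibitem[Loo14]{Loo14} E.~Looijenga, \emph{Discrete automorphism groups of convex cones of finite type}, Compos. Math. \textbf{150} (2014).

\bibitem[LSX26a]{LSX1} V.~Lazi\'c, I.~Stenger and Z.~Xie, \emph{Generalised Cone Conjecture, I: Beyond Calabi--Yau}, arXiv:2608.26079.

\bibitem[LSX26b]{LSX2} V.~Lazi\'c, I.~Stenger and Z.~Xie, \emph{Generalised Cone Conjecture, II: Generic Sakai surfaces}, arXiv:2608.27001.

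\bibitem[LSX26c]{LSX3} V.~Lazi\'c, I.~Stenger and Z.~Xie, \emph{Generalised Cone Conjecture, III: Non-generic Sakai surfaces}, arXiv:2610.10115.

\bibitem[LT22]{LT22} V.~Lazi\'c and N.~Tsakanikas, \emph{Special MMP for log canonical generalised pairs} (with an appendix joint with X.~Jiang), Selecta Math. \textbf{28} (2022).

\bibitem[Nak05]{Nak05} M.~Nakamaye, \emph{Seshadri constants at very general points}, Trans. Amer. Math. Soc. \textbf{357} (2005).

\bibitem[Ope26a]{Ope26a} OpenAI, \emph{Log abundance in characteristic zero}, preprint, 2026, github.com/openai/math.

\bibitem[Ope26b]{Ope26b} OpenAI, \emph{Minimal models and Mori fibre spaces for generalized log canonical $\Q$-pairs}, preprint, 2026, github.com/openai/math.

\bibitem[Ope26c]{Ope26c} OpenAI, \emph{Bounded anticanonical metrics on klt pairs and torus quotients}, preprint, 2026, github.com/openai/math.

\bibitem[PS12]{PS12} A.~Prendergast-Smith, \emph{The cone conjecture for abelian varieties}, J. Math. Sci. Univ. Tokyo \textbf{19} (2012).

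\bibitem[Sun08]{Sun08} X.~Sun, \emph{Direct images of bundles under Frobenius morphism}, Invent. Math. \textbf{173} (2008).

\bibitem[SX23]{SX23} I.~Stenger and Z.~Xie, \emph{Cones of divisors on $\mathbb P^3$ blown up at eight very general points}, preprint, 2023.

\bibitem[Tot10]{Tot10} B.~Totaro, \emph{The cone conjecture for Calabi--Yau pairs in dimension 2}, Duke Math. J. \textbf{154} (2010).

\bibitem[TX23]{TX23} N.~Tsakanikas and L.~Xie, \emph{Remarks on the existence of minimal models of log canonical generalized pairs}, arXiv:2301.09186.

\bibitem[Xu26]{Xu26} F.~Xu, \emph{On the cone conjecture and boundedness of rationally connected pairs}, arXiv:2612.18546.

\end{thebibliography}

\end{document}
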